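\documentclass{article}
\usepackage{amsmath,amssymb}
\renewcommand{\baselinestretch}{1.2}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}

\newcommand{\Cox}{\hfill$\Box$\vspace{2ex}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\E}{{\bf E}}
\renewcommand{\P}{{\bf P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\ee}{\epsilon}
\newcommand{\gh}{\hat g}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
{\large\bf REINFORCED RANDOM WALK ON EXPANDERS AND\\
NONAMENABLE GRAPHS: LOCALITY AND THE CRITICAL CASE}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{4ex}

\noindent{\bf ABSTRACT:}\\
The phase transition of reinforced random walk, known explicitly on trees, is
shown to govern graphs with cycles as well. On a sequence of expanders the walk
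spreads over a positive fraction of the vertices if and only if it is transient
on the local limit, and its occupation profile then has an explicit limit law.
In particular, on random regular graphs the transition occurs exactly at the
threshold of the tree, and there is no intermediate phase. The same method
shows that the critical walk is recurrent on every nonamenable Cayley graph.
The results cover both edge-reinforced random walk and the vertex-reinforced
jump process.
\vspace{3ex}

\section{Introduction}

The subject of this paper is the location and nature of the transition between
recurrence and transience for reinforced random walk on graphs of exponential
growth. On a tree, such a walk is a random walk in a random environment (RWRE)
with essentially independent increments. This observation gave the threshold
for the binary tree in \cite{Pe1}, and for all trees in terms of the branching
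number in \cite{LP}; see \cite{BS} for the continuous-time process. Pemantle
\cite{Pe2} then took up critical RWRE on trees of exponential growth. He showed
that for ``top-heavy'' environments the critical walk is recurrent unless the
tree exceeds the critical growth by a factor of order $e^{cn^{1/3}}$.

Once the graph has cycles, the walk is still an RWRE, but the independence is
gone. The environment is now a marginal of the supersymmetric
${\mathbb H}^{2|2}$ model of the Anderson transition \cite{ST,DSZ}. It is known
that strong reinforcement gives recurrence \cite{ST,ACK}, that weak
reinforcement gives transience on ${\mathbb Z}^d$, $d\geq3$, and on nonamenable
graphs \cite{ST,DST,ACK}, and that there is a single transition \cite{Po}. The
arguments for transience are perturbative and do not reach the critical point.
Nor is it obvious that the threshold of the infinite tree should be the relevant
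one for large graphs which look like trees. Poudevigne-Auboiron and Wildemann
\cite{PW} found that on large finite trees there is a second threshold. Between
the two, the fraction of time spent at the start is a power of the volume with
exponent strictly between $-1$ and $0$. Whether a phase of this kind survives on
random regular graphs has been much debated for the Anderson model itself
\cite{DAKS,TMS}.

Here it is proved that on expanders there is no second threshold: whether the
walk delocalizes is decided, for every value of the parameter, by its type on
the local limit. It is also proved that the recurrence of the critical walk
extends from regular trees to all nonamenable Cayley graphs. The setting is as
follows.

All graphs are connected and have bounded degree. Given edge weights
$W_{xy}>0$, the {\em vertex-reinforced jump process} jumps from $x$ to a
neighbor $y$ at rate $W_{xy}L_y$, where $L_y$ is one plus the time spent so far
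at $y$. Fix $a>0$. Two choices of weights are treated together:
\begin{equation}\label{weights}
W_{xy}\equiv a,\qquad\mbox{or}\qquad
W_{xy}\mbox{ i.i.d.\ with the Gamma}(a,1)\mbox{ law}.
\end{equation}
In the second case the sequence of vertices visited is the
{\em edge-reinforced random walk} with initial weights $a$ \cite{ST}. Either
process is called {\em the walk}, and probabilities include an average over the
weights.

On an infinite graph, Sabot and Zeng \cite{SZ} constructed a random function
$\psi$ on the vertices, recalled in Section~2. It vanishes identically when the
walk is recurrent and is everywhere positive when the walk is transient. On a
finite graph, the fractions of time spent at the vertices converge to a random
probability measure, the {\em occupation measure}.

\begin{defn}
Finite graphs $G_n$ with $N=N_n\to\infty$ vertices are {\em expanders} if their
degrees are at most some $\Delta$ and there is a $\kappa>0$ such that at least
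$\kappa|S|$ edges leave every set $S$ of at most $N/2$ vertices. They
{\em converge locally} to a random rooted graph $(G,o)$ if, for each $r$, the
ball of radius $r$ about a uniform vertex converges in law to the ball $B(o,r)$
of $G$.
\end{defn}

Start the walk on $G_n$ at a uniform vertex $z$. Let $\mu_n$ be its occupation
measure, and let $R_n$ be the number of distinct vertices visited before the
first return to $z$.

\begin{thm}\label{main}
Let $G_n$ be expanders converging locally to $(G,o)$. The walk on $G$ is either
almost surely transient or almost surely recurrent.
\begin{quote}
$(i)$ If it is transient, then the empirical distribution of the $N$ numbers
$N\mu_n(x)$ converges in probability to the law of $\psi(o)$, which is positive
and has mean one. The variable $N\mu_n(z)$ converges in law to the size-biased
version of $\psi(o)$, and $\E R_n/N$ converges to a positive limit.

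$(ii)$ If it is recurrent, then $N\mu_n(z)\to\infty$ in probability, there are
random sets of $o(N)$ vertices whose $\mu_n$-measure tends to one in
probability, and $R_n$ is tight.
\end{quote}
\end{thm}

For tree-like graphs the criterion is explicit. Let $T_d$ be the $d$-regular
tree, $d\geq3$, and for a weight $W$ as in (\ref{weights}) put
\begin{equation}\label{Idef}
I(a)=\E\,\sqrt{\frac{W}{2\pi}}\int_{-\infty}^\infty e^{-W(\cosh t-1)}\,dt
=\E\int_0^\infty\frac{e^{-s}\,ds}{\sqrt{\pi s\,(1+s/(2W))}} .
\end{equation}
This increases continuously and strictly from $0$ to $1$. For the
edge-reinforced walk it equals
$\Gamma(\frac a2+\frac14)^2/[\Gamma(\frac a2)\Gamma(\frac a2+\frac12)]$. The walk
on $T_d$ is transient when $(d-1)I(a)>1$ \cite{Pe1,LP,BS}. For the
edge-reinforced walk and $d=3$, equality holds at the value $1/a\approx4.29$ of
\cite{Pe1}.

\begin{cor}\label{rrg}
Let $G_n$ be uniformly random $d$-regular graphs, or $d$-regular expanders with
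girth tending to infinity. If $(d-1)I(a)>1$ then conclusion $(i)$ holds, and in
particular $\mu_n(z)$ is of order $1/N$. If $(d-1)I(a)\leq1$ then conclusion
$(ii)$ holds. If $(d-1)I(a)<1$ then moreover $1/\mu_n(z)$ is tight.
\end{cor}

The second theorem concerns infinite graphs. Call a graph
{\em $\rho$-nonamenable} if it is vertex-transitive and unimodular and its
simple random walk has spectral radius at most $\rho<1$. Every Cayley graph of a
nonamenable group has this property for some $\rho$. By \cite{Po} there is a
value $a_c(G)$ below which the walk is recurrent and above which it is
transient.

\begin{thm}\label{nonam}
Let $G_n$ be $\rho$-nonamenable graphs converging locally to $G$. If the walk on
$G$ with parameter $a$ is transient and $a_n\to a$, then the walk on $G_n$ with
parameter $a_n$ is transient for all large $n$. Consequently:
\begin{quote}
$(i)$ on every $\rho$-nonamenable graph the walk is recurrent at $a=a_c$;

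$(ii)$ $\limsup a_c(G_n)\leq a_c(G)$;

$(iii)$ if $G=T_d$, then $a_c(G_n)$ converges to the root of $(d-1)I(a)=1$.
\end{quote}
\end{thm}

\noindent{\bf Remark:} The models for these statements are theorems on
percolation: \cite{ABS} for expanders, \cite{BNP} for locality, and \cite{BLPS}
for the critical case. The proofs for expanders and for locality use
sprinkling, for which the reinforced environment offers no evident substitute,
and the argument here is different. Two things are not settled below: the
inequality $\liminf a_c(G_n)\geq a_c(G)$ when $G$ is not a tree, and the exact
order of $\mu_n(z)$ at the critical point of Corollary~\ref{rrg}.
\vspace{2ex}

The proof of Theorem~\ref{main} has three steps. Section~2 recalls how the walk
is encoded by the Green function of a random Schr\"odinger operator $H$.
Expansion forces this Green function, divided by a typical value, to converge
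locally to a stationary positive solution of $Hu=0$. The second step, in
Section~3, is a Liouville theorem (Lemma~\ref{liouville}): in the transient
phase every such solution is a multiple of $\psi$. The last step, in Section~4,
is an electrical argument which shows that the typical value does not tend to
zero, and finds its law (Proposition~\ref{green}). Section~5 deduces
Theorem~\ref{nonam} from the same Liouville theorem by a continuity argument.

\section{Reductions}

Let $U$ be a finite set with symmetric weights $W_{xy}\geq0$, $W_{xx}=0$, and
let $\eta\in[0,\infty)^U$. For $\beta\in{\mathbb R}^U$ let $H=2\beta-W$, where
$\beta$ acts as a diagonal matrix. The function
\begin{equation}\label{density}
\Big(\frac2\pi\Big)^{|U|/2}\frac{\one_{\{H>0\}}}{\sqrt{\det H}}
\exp\Big(-\frac12\ip{\one}{H\one}-\frac12\ip{\eta}{H^{-1}\eta}+\ip{\eta}{\one}\Big)
\end{equation}
is the density of a probability law $\nu^{W,\eta}$ for $\beta$. With
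$s_x=\sqrt{1+\lambda_x}$, $\lambda_x\geq 0$, its Laplace transform is
\begin{equation}\label{laplace}
\E e^{-\ip{\lambda}{\beta}}=
\exp\Big(-\sum_{\{x,y\}}W_{xy}(s_xs_y-1)-\sum_x\eta_x(s_x-1)\Big)\prod_x s_x^{-1}.
\end{equation}
These formulas are from \cite{STZ,SZ,LW}.

Now take a graph with weights (\ref{weights}) and a constant $h\geq0$, which is
zero except in Section~5. For a finite set $U$ of vertices write
$$W_x=\sum_yW_{xy},\qquad \eta_U(x)=\sum_{y\notin U}W_{xy}.$$
By (\ref{laplace}) there is a field $\beta$ on the whole graph whose restriction
to each finite $U$ has law $\nu^{W,\eta_U+h}$, given $W$. Also by
(\ref{laplace}), the field $(W,\beta)$ has finite range of dependence, its law
on a ball depends only on the next larger ball, and this law is weakly
continuous in $(a,h)$. Let $H=2\beta-W$, let $g_U$ be the inverse of the
restriction of $H$ to $U$, and put
$$\psi_U=g_U(\eta_U+h).$$
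The entries of $g_U$ are nonnegative and increase with $U$. On a finite graph
write $g=H^{-1}$. On an infinite graph write $\gh=\lim g_U$. Abbreviate
$\psi^r(x)=\psi_{B(x,r)}(x)$. The following results will be quoted.

\begin{pr}\label{known}
\begin{quotation}
$(i)$ {\rm\cite{SZ,LW}} Let $\beta$ have law $\nu^{W,\eta}$ on the disjoint
union of $S$ and $T$. Given $\beta|_S$, the Schur complement
$\check H=H_{TT}-W_{TS}\,g_S\,W_{ST}$ is distributed as the matrix $H$ under
$\nu^{\check W,\check\eta}$. Here $\check W=W_{TT}+W_{TS}\,g_S\,W_{ST}$ off the
diagonal, and $\check\eta=\eta_T+W_{TS}\,g_S\,\eta_S$.

$(ii)$ {\rm\cite{SZ}} On an infinite graph, given $W$, the variables $\psi_U(x)$
form a martingale of mean one along any exhaustion. For $h=0$ the limit $\psi$
solves $H\psi=0$, and $\gh$ is finite. The walk is a mixture of Markov chains,
which are recurrent when $\psi\equiv0$ and transient when $\psi>0$.

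$(iii)$ {\rm\cite{ST,STZ}} On a finite graph with $h=0$, the walk from $z$ can
be coupled with $\beta$ so that its occupation measure is
$\mu(x)=g(z,x)/\sum_yg(z,y)$ and, given $(W,\beta)$, its jumps are those of the
Markov chain with conductances $W_{xy}g(z,x)g(z,y)$. The law of $\mu$ has the
form $\mu(z)\,Q(d\mu)$, where the measure $Q$ does not depend on $z$.

$(iv)$ {\rm\cite{Po}} For fixed weights, $\E\sqrt{\psi_U(x)}$ is nondecreasing in
the weights and in $h$.
\end{quotation}
\end{pr}

\noindent In $(ii)$ and $(iv)$, the constant $h$ is just the weight of an extra
edge from each vertex to the exterior of $U$. Any two exhaustions have
subsequences that interlace, so $\psi$ does not depend on the exhaustion. Three
consequences will be used repeatedly.

First, replace $\eta$ by $\eta+b$ in (\ref{density}) and integrate. For $b\geq0$
this gives
\begin{equation}\label{expid}
\E\exp\Big(-\ip{b}{\psi_U}-\frac12\ip{b}{g_Ub}\Big)=e^{-\ip{b}{\one}} .
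\end{equation}
On a finite graph with $h=0$, the case where $U$ is the whole graph says that
\begin{equation}\label{levy}
\ip{b}{gb}\mbox{ has the law of }\ip{b}{\one}^2/(2\gamma),
\end{equation}
where $\gamma$ always denotes a Gamma$(1/2,1)$ variable.

Second, part $(i)$ with $T=\{x\}$ shows that $Y=\psi_U(x)=\check\eta/\check H$ is
a mixture of inverse Gaussian variables of mean one, provided that $h>0$ or $U$
is a proper subset of the graph. Such variables satisfy $\E Yf(Y)=\E f(1/Y)$,
whence
\begin{equation}\label{sym}
\E(Y;Y>K)\leq\P(Y\leq1/K).
\end{equation}
This inequality passes to $L^1$ limits. A family that satisfies it is uniformly
integrable as soon as the reciprocals are tight. In particular, if $\psi>0$
almost surely then $\E\psi(o)=1$ (compare \cite{Ra}).

Third, if $u>0$ and $Hu\geq0$, then $W_{xy}u(y)\leq2\beta_xu(x)$. So for
neighbors $x$ and $y$,
\begin{equation}\label{harnack}
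|\ln u(x)-\ln u(y)|\leq\ln^+\frac{2\beta_x}{W_{xy}}+\ln^+\frac{2\beta_y}{W_{xy}} .
\end{equation}
Since $\E(2\beta_x\,|\,W)=1+h+W_x$, the right side has bounded expectation,
uniformly for bounded degrees, $h\leq1$ and $a$ in a compact subset of
$(0,\infty)$.

A random rooted graph with marks is {\em unimodular} if
$\E\sum_xF(o,x)=\E\sum_xF(x,o)$ for every nonnegative isomorphism-invariant
function $F$ of a marked graph and two of its vertices. This is the mass
transport principle. It holds for any finite marked graph with a uniform root,
and for a unimodular transitive graph with invariant random marks. It is
preserved under local weak limits \cite{AL}.

Expansion enters through the next lemma. The argument for $(ii)$ is a familiar
one for i.i.d.\ labels \cite{LN}.

\begin{lem}\label{cheeger}
$(i)$ If $f$ is a function on one of the expanders $G_n$, with median $m$, then
$$\sum_x|f(x)-m|\leq\kappa^{-1}\sum_{\{x,y\}:\,x\sim y}|f(x)-f(y)| .$$
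$(ii)$ Let $G$ be $\rho$-nonamenable of degree $d$, and let $f(x)$ be a real
measurable function of the isomorphism class of $(G,x,W,\beta)$. If $m$ is a
median of the law of $f(o)$, then
$$\E|f(o)-m|\leq\frac1{(1-\rho)d}\,\E\sum_{y\sim o}|f(o)-f(y)| .$$
\end{lem}

\pf By integration over level sets it suffices to treat indicators, for which
$(i)$ is the definition. For $(ii)$, let $P$ average a function over the
neighbors of the root. By unimodularity $P$ is self-adjoint on $L^2$. Suppose
that $f$ has mean zero and depends only on a bounded ball. Then
$\E f(o)f(x)=0$ for all but finitely many $x$, so
$$\ip{f}{P^kf}=\sum_xp_k(o,x)\,\E f(o)f(x)=O(\rho^k),$$
where $p_k$ is the kernel of simple random walk. Hence the spectral measure of
$f$ lives on $[-\rho,\rho]$. Such $f$ are dense among the functions of mean
zero. For an indicator $f$ of mean $p$ it follows that
$$(1-\rho)\,p(1-p)\leq\ip{f}{(1-P)f}=\frac1{2d}\,\E\sum_{y\sim o}|f(o)-f(y)| ,$$
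and $\min(p,1-p)\leq2p(1-p)$. \Cox

\section{Harmonic functions and two estimates}

Throughout this section $h=0$. When $\psi>0$, the {\em $\psi$-chain} is the
Markov chain with transition probabilities $W_{xy}\psi(y)/(2\beta_x\psi(x))$. Its
Green function is $2\beta_y\gh(x,y)\psi(y)/\psi(x)<\infty$, so it is transient.
On a nonamenable graph $H$ may have many positive harmonic functions. The point
of the following lemma is that only the multiples of $\psi$ can be chosen in a
stationary way, even with the help of extra randomness.

\begin{lem}\label{liouville}
Let $(G,o)$ be an infinite random graph of bounded degree, carrying $W$ and
$\beta$ as in Section~2, and suppose that $\psi>0$ almost surely.
\begin{quote}
$(i)$ If $(G,o,W,\beta,u)$ is unimodular, where $0\leq u<\infty$ and $Hu\geq0$,
then $u/\psi$ is almost surely a constant function.

$(ii)$ If $(G,o,W,\beta,C)$ is unimodular, where $C$ is a set of vertices, then
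almost surely on $\{C\neq\emptyset\}$ the $\psi$-chain visits $C$ infinitely
often.
\end{quote}
\end{lem}

\pf The function $\eta_{B(o,r)}$ is supported on the sphere of radius $r$, and
$\eta_{B(o,r)}(x)\leq W_x$. Therefore
\begin{equation}\label{diverge}
\sum_x\gh(o,x)W_x\ \geq\ \sum_r\big(g_{B(o,r)}\eta_{B(o,r)}\big)(o)
\ =\ \sum_r\psi^r(o)\ =\ \infty,
\end{equation}
because $\psi^r(o)\to\psi(o)>0$.

Fix $c>0$, and let $v=\min(u,c\psi)$ and $k=Hv$. The off-diagonal entries of $H$
are nonpositive, so $k\geq0$. For the same reason $g_Uk\leq v$ on each finite
set $U$, and hence $\gh k\leq v\leq c\psi$. Apply the mass transport principle
to $F(x,y)=W_x\gh(x,y)k(y)$:
$$\E\Big[k(o)\sum_x\gh(o,x)W_x\Big]=\E\big[W_o\,(\gh k)(o)\big]
\leq c\,\E\,W_o\psi(o)\leq c\,\E W_o<\infty .$$
By (\ref{diverge}), $k(o)=0$ almost surely. By unimodularity, $k\equiv0$.

Thus $\min(u/\psi,c)$ is harmonic for the $\psi$-chain, for all rational $c>0$ at
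once. If $u/\psi$ took different values at two neighbors, choose $c$ strictly
between them. Then $\min(u/\psi,c)$ would attain its maximum at a vertex with a
neighbor of smaller value, which is impossible. This proves $(i)$.

For $(ii)$, let $p(x)$ be the probability that the $\psi$-chain from $x$ hits
$C$. Then $H(\psi p)\geq0$, so $p$ is constant by $(i)$. It equals one on $C$.
The chain therefore hits $C$ almost surely from every vertex, and so does so
infinitely often. \Cox

The first estimate is a standard pruning of an expander.

\begin{lem}\label{prune}
Declare a set $B$ of fewer than $\kappa N/10$ edges of $G_n$ to be bad, and the
others good. There is a set $C$ containing all but at most $2|B|/\kappa$
vertices such that for every function $f$, with mean $\bar f$ over $C$,
$$\sum_{x\in C}(f(x)-\bar f)^2\leq K\sum_{\{x,y\}\ {\rm good}}(f(x)-f(y))^2 .$$
The constant $K$ depends only on $\kappa$ and $\Delta$.
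\end{lem}

\pf Call $S$ {\em loose} if at most $\kappa|S|/2$ good edges leave it. By
expansion, a loose set with $|S|\leq N/2$ has $|S|\leq2|B|/\kappa$. Let $S$ be a
largest loose set of size at most $N/2$, possibly empty, and let $C$ be its
complement.

Suppose that $T\subset C$, that $0<|T|\leq|C|/2$, and that at most $\kappa|T|/2$
good edges join $T$ to $C\setminus T$. Then $S\cup T$ is loose, so
$N/2<|S\cup T|\leq(N+|S|)/2$. Expansion of the complement of $S\cup T$ gives
$$\frac{\kappa(N-|S|)}2-|B|\leq\frac{\kappa(N+|S|)}4 .$$
Since $\kappa|S|\leq2|B|$, this forces $|B|\geq\kappa N/10$, a contradiction. So
the good edges inside $C$ form an expander with constant $\kappa/2$, and the
assertion is Cheeger's inequality. \Cox

The second estimate shows that no graph of degree at most $d$ is transient below
the threshold of $T_d$. It is a fractional moment bound in the manner of
\cite{DS}, with the constant of the tree.

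\begin{lem}\label{saw}
Let $U$ be a finite proper subset of a graph, and let $x\in U$. Then
$$\E\sqrt{\psi_U(x)}\leq\sum_\omega I(a)^{|\omega|},$$
where the sum is over self-avoiding paths $\omega$ from $x$, stopped on first
leaving $U$, and $|\omega|$ is the number of edges.
\end{lem}

\pf Write $\omega=(x_0,\ldots,x_m)$ and $w_i=W_{x_{i-1}x_i}$. Let $\check H$ be
the Schur complement of $H_{UU}$ on $T=\{x_0,\ldots,x_{m-1}\}$. Expand
$\psi_U(x)$ as a sum over all paths from $x$ to the exterior of $U$, and erase
loops. By Cramer's rule,
$$\psi_U(x)=\sum_\omega w_1\cdots w_m\prod_{i=0}^{m-1}
g_{U\setminus\{x_0,\ldots,x_{i-1}\}}(x_i,x_i)
=\sum_\omega\frac{w_1\cdots w_m}{\det\check H}.$$
The square root of the sum is at most the sum of the square roots.

Condition on $W$ and on $\beta|_{U\setminus T}$, and use the Gaussian integral
$$(\det\check H)^{-1/2}=(2\pi)^{-m/2}\int e^{-\ip{\phi}{\check H\phi}/2}\,d\phi .$$
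Substitute $\phi_y=\sinh\theta_y$. By Proposition~\ref{known}$(i)$ and
(\ref{laplace}) with $\lambda=\phi^2$, the conditional mean of
$(\det\check H)^{-1/2}$ is
$$(2\pi)^{-m/2}\int\exp\Big(-\sum_{\{y,y'\}}\check W_{yy'}
\big(\cosh(\theta_y-\theta_{y'})-1\big)-\sum_y\check\eta_y(\cosh\theta_y-1)\Big)\,d\theta .$$
Every term in the two sums is nonnegative. Also $\check W_{x_{i-1}x_i}\geq w_i$
for $i<m$, and $\check\eta_{x_{m-1}}\geq w_m$. Keeping only these terms bounds
the expression by $\prod_i(2\pi)^{-1/2}\int e^{-w_i(\cosh t-1)}\,dt$. Multiply
by $\sqrt{w_1\cdots w_m}$ and average over the independent weights. \Cox

\section{Proof of the main theorem}

Begin with the zero-one law, which reflects the ergodicity of limits of
expanders. Let $S$ be the set of vertices $x$ of $G_n$ with $\psi^r(x)>\ee$.
Since the range of dependence is finite, $|S|/N$ converges in probability to
$p=\P(\psi^r(o)>\ee)$. Expansion then gives
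$$\min(p,1-p)\leq\kappa^{-1}\,\E\,\#\{y\sim o:\psi^r(o)>\ee\geq\psi^r(y)\}.$$
Let $r\to\infty$, and then let $\ee\to0$ through continuity points of the law of
$\psi(o)$. The right side tends to zero, because $\psi$ is either positive
everywhere or zero everywhere. Hence $\P(\psi>0)$ is $0$ or $1$.

The transient case rests on the following description of the Green function.

\begin{pr}\label{green}
Suppose that $\psi>0$ almost surely on $G$, and let $x_1,x_2,\ldots$ be
independent uniform vertices of $G_n$. Let $(G_i,o_i,W,\beta)$, $i\geq1$, be
independent copies of $(G,o,W,\beta)$, and write $\psi_i=\psi(o_i)$ and
$\gh_i=\gh(o_i,o_i)$. Then the marked neighborhoods of the $x_i$ converge in law
to these copies, and jointly with this,
\begin{equation}\label{rankone}
g(x_i,x_j)\ \Longrightarrow\ \gh_i\one_{\{i=j\}}+\frac{\psi_i\psi_j}{2\gamma},
\end{equation}
where $\gamma$ is independent of the copies.
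\end{pr}

\noindent{\bf Remark:} In \cite{SZ} the kernel $\gh+\psi\psi^T/(2\gamma)$ arises
from wiring the boundary of a large ball. Thus (\ref{rankone}) says that an
expander wires itself.
\vspace{2ex}

\pf {\em Step 1: passing to a limit.} Take one more independent uniform vertex
$x_0$. Let $u$ be the multiple of $g(x_0,\cdot)$ for which $\ln u$ has median
zero. Then $u>0$ and $Hu\geq0$, with equality away from $x_0$. By
(\ref{harnack}) and Lemma~\ref{cheeger}$(i)$,
\begin{equation}\label{tight}
\sup_n\E|\ln u(x_1)|<\infty .
\end{equation}
The values of $g$ are tight by (\ref{levy}) and the inequality
$g(x,y)^2\leq g(x,x)g(y,y)$.

Every subsequence therefore has a further subsequence along which the marked
graphs $(G_n,x_i,W,\beta,u,g(x_i,\cdot))$ and the numbers $g(x_i,x_j)$, for
$i,j\geq1$, converge jointly in law. Call the limits
$(G_i,o_i,W,\beta,u,g_i)$ and $g_{ij}$, so that $g_{ii}=g_i(o_i)$. The mutual
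distances of $x_0,x_1,\ldots$ tend to infinity in probability. Hence the
$(G_i,o_i,W,\beta)$ are independent copies of $(G,o,W,\beta)$, and on $G_i$ we
have
$$u>0,\qquad Hu=0,\qquad Hg_i=\one_{\{o_i\}} .$$
It remains to identify the $g_{ij}$.

{\em Step 2: $u$ is a multiple of $\psi$.} Each $(G_i,o_i,W,\beta,u)$ is
unimodular. By Lemma~\ref{liouville}$(i)$, $u=c_i\psi$ on $G_i$ for some random
$c_i\in(0,\infty)$. Apply Lemma~\ref{cheeger}$(i)$ on $G_n$ to the bounded
function $q=u/(u+\psi^r)$:
$$\E|q(x_1)-q(x_2)|\leq\kappa^{-1}\,\E\sum_{y\sim x_1}|q(x_1)-q(y)| .$$
Let $n\to\infty$ and then $r\to\infty$. The right side tends to zero, and the
left side tends to $\E|c_1/(1+c_1)-c_2/(1+c_2)|$. So all the $c_i$ are equal.

{\em Step 3: the value at infinity.} We claim that for $i\neq j$,
\begin{equation}\label{key}
\frac{g_{ij}}{u(o_j)}=\frac{g_{ii}-\gh_i}{u(o_i)}\qquad\mbox{almost surely.}
\end{equation}
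On $G_n$ let $F=g(x_i,\cdot)/u$. At each vertex other than $x_i$, the value of
$F$ is at most a weighted average of its values at the neighbors, because
$H(uF)=0$ and $Hu\geq0$ there. Hence $0\leq F\leq F(x_i)$. Summation by parts
gives
$$g(x_i,x_i)=\ip{uF}{H(uF)}
=\sum_{\{x,y\}}W_{xy}u(x)u(y)(F(x)-F(y))^2+\ip{F^2u}{Hu},$$
and the last term is nonnegative.

Fix $\ee>0$, and call an edge bad if $W_{xy}u(x)u(y)<\ee$. Let $C$ be the set
given by Lemma~\ref{prune}, chosen without reference to $x_1,x_2,\ldots$. If
there are at least $\kappa N/10$ bad edges, let $C$ be empty. In either case $C$
misses at most $10|B|/\kappa$ vertices. By (\ref{tight}) there is therefore a
function $\delta(\ee)$, tending to zero with $\ee$, such that
$\P(x_1\notin C)\leq\delta(\ee)$ for all $n$. Let $\ell$ be the mean of $F$ over
$C$, or zero if $C$ is empty. Then $0\leq\ell\leq F(x_i)$, and
\begin{equation}\label{l2}
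\sum_{x\in C}(F(x)-\ell)^2\leq K\ee^{-1}g(x_i,x_i).
\end{equation}
Pass to a further subsequence along which $\ell$ and the marks $\one_C$ also
converge, and keep the same names for the limits.

The vertex $x_j$ is uniform and independent of $F$ and $C$, and the right side
of (\ref{l2}) is tight. So $(F(x_j)-\ell)\one_C(x_j)\to0$ in probability. In the
limit this says that
\begin{equation}\label{far}
g_{ij}/u(o_j)=\ell\qquad\mbox{on }\{o_j\in C\}.
\end{equation}

Next consider $F=g_i/u$ on $G_i$. Since $u$ is a multiple of $\psi$, the
function $F$ is bounded and superharmonic for the $\psi$-chain $(X_t)$ started
at $o_i$. Thus $F(X_t)$ converges almost surely. By (\ref{l2}) and Fatou's
lemma, $F-\ell$ is square summable over $C$. The graph $(G_i,o_i,W,\beta,C)$ is
unimodular. On $\{o_i\in C\}$, Lemma~\ref{liouville}$(ii)$ and transience show
that the chain visits infinitely many distinct vertices of $C$. So the limit of
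$F(X_t)$ is $\ell$. If $\tau_r$ is the exit time from $B(o_i,r)$, the equation
$Hg_i=\one_{\{o_i\}}$ gives
$$g_i(o_i)=g_{B(o_i,r)}(o_i,o_i)+u(o_i)\,E\,F(X_{\tau_r}),$$
where $E$ averages over the chain only. By bounded convergence,
\begin{equation}\label{near}
g_{ii}=\gh_i+u(o_i)\,\ell\qquad\mbox{on }\{o_i\in C\}.
\end{equation}
By (\ref{far}) and (\ref{near}), the identity (\ref{key}) holds with probability
at least $1-2\delta(\ee)$. It does not involve $\ee$, so the claim follows.

{\em Step 4: the constant.} By Step 2 and (\ref{key}),
$g_{ij}/(\psi_i\psi_j)=(g_{ii}-\gh_i)/\psi_i^2$ for $i\neq j$. The left side is
symmetric in $i$ and $j$. Hence there is a single random variable $A$ with
$$g_{ij}=\gh_i\one_{\{i=j\}}+A\psi_i\psi_j\qquad\mbox{for all }i,j .$$
By (\ref{levy}), for every $k$ the variable
\begin{equation}\label{avg}
\frac1{k^2}\sum_{i,j\leq k}g_{ij}
=A\Big(\frac1k\sum_{i\leq k}\psi_i\Big)^2+\frac1{k^2}\sum_{i\leq k}\gh_i
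\end{equation}
has the law of $1/(2\gamma)$. As $k\to\infty$ the first term tends to $A$, since
$\E\psi_1=1$.

To handle the second term, let $b>0$ and $Z_b=1-e^{-b^2\gh_1/2}$. Passing to the
limit in (\ref{expid}) gives $\E e^{-b\psi_1}(1-Z_b)=e^{-b}$. As $b\to0$,
therefore,
$$\E Z_b\leq\E\,e^{-b\psi_1}Z_b+b\,\E\,\psi_1Z_b
=\big(\E e^{-b\psi_1}-e^{-b}\big)+o(b)=o(b).$$
Taking $b=1/k$ shows that
$\E\exp(-\sum_{i\leq k}\gh_i/(2k^2))=(1-o(1/k))^k\to1$. So the second term of
(\ref{avg}) tends to zero in probability, and $A$ has the law of $1/(2\gamma)$.

Finally, the joint law of $A$ and the copies is invariant under finite
permutations of the copies, and the copies are i.i.d. In an expectation
$\E f(A)\Phi(\mbox{copies }1,\ldots,k)$ we may thus replace $\Phi$ by its average
over many disjoint blocks of $k$ copies. The law of large numbers then shows
that $A$ is independent of the copies. All subsequential limits agree, which
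proves the proposition. \Cox

\noindent{\bf Proof of Theorem \ref{main}$(i)$:} Take $z=x_1$. Let
$v=g(z,\cdot)/g(z,z)$, and let $\bar v$ be its mean over the vertices, so that
$N\mu_n=v/\bar v$. By (\ref{rankone}), jointly for $j\geq2$,
$$v(x_j)\Longrightarrow L\psi_j,\qquad
L=\frac{\psi_1}{2\gamma\gh_1+\psi_1^2}>0 .$$
Away from $z$ we have $v=\psi_U$, where $U$ is the complement of $z$. Hence
(\ref{sym}) applies, and $v(x_2)$ is uniformly integrable. It follows that the
average of $v(x_2),\ldots,v(x_{k+1})$ approximates $\bar v$ in $L^1$ as
$k\to\infty$, uniformly in $n$. Therefore $\bar v\Rightarrow L$ jointly with the
above, and
$$\big(N\mu_n(x_2),N\mu_n(x_3)\big)\Longrightarrow(\psi_2,\psi_3).$$
The two limits are independent, so the empirical distribution converges in
probability.

Since $z$ is uniform, Proposition~\ref{known}$(iii)$ says that the conditional
law of $z$ given $\mu_n$ is $\mu_n$. That is, for bounded $f$,
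\begin{equation}\label{reroot}
\E f(N\mu_n(z))=\E\big[N\mu_n(x_2)\,f(N\mu_n(x_2))\big].
\end{equation}
Both $N\mu_n(x_2)$ and its limit have mean one, so these variables are uniformly
integrable. For bounded continuous $f$, the right side of (\ref{reroot}) thus
tends to $\E\psi(o)f(\psi(o))$.

It remains to consider $R_n$. For $x\neq z$ put
$g'(x,y)=g(x,y)-g(x,z)g(z,y)/g(z,z)$. The chain of
Proposition~\ref{known}$(iii)$, started at $y$, hits $x$ before $z$ with
probability $g(z,x)g'(x,y)/[g(z,y)g'(x,x)]$. Moreover
$$\sum_yW_{zy}g'(x,y)=\frac{g(x,z)}{g(z,z)},\qquad
\sum_yW_{zy}g(z,y)=2\beta_zg(z,z)-1 .$$
So, given $(W,\beta)$, the walk hits $x$ before returning to $z$ with probability
$$\frac{g(z,x)^2}{\big(g(z,z)g(x,x)-g(z,x)^2\big)\big(2\beta_zg(z,z)-1\big)} .$$
Take $x=x_2$. By Proposition~\ref{green} this converges in law to a strictly
positive variable; both factors of the denominator have positive finite limits,
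since $\gh_i\geq1/(2\beta_{o_i})$. The probability is at most one, and its
expectation is $\E R_n/N+O(1/N)$. \Cox

\noindent{\bf Proof of Theorem \ref{main}$(ii)$:} Now $\psi\equiv0$, so by
(\ref{expid}) the variable $\gh(o,o)$ has the law of $1/(2\gamma)$. By
(\ref{levy}), so has $g(z,z)$. Let $U=B(z,r)$, and extend $g_U$ by zero. Then
$g_U(z,z)\leq g(z,z)$, and $g_U(z,z)$ converges in law to $\gh(o,o)$ as
$n\to\infty$ and then $r\to\infty$. Hence $(g-g_U)(z,z)\to0$ in probability in
the same double limit.

As quadratic forms, $0\leq g-g_U\leq g$. By the Cauchy--Schwarz inequality,
$$\frac1N\sum_yg(z,y)\leq\frac1N\sum_yg_U(z,y)
+\sqrt{(g-g_U)(z,z)}\ \sqrt{\frac{\ip{\one}{g\one}}{N^2}} .$$
For fixed $r$ the first term tends to zero, and the last factor is tight by
(\ref{levy}). So the left side tends to zero in probability, while the law of
$g(z,z)$ is fixed. This proves that $N\mu_n(z)\to\infty$.

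By (\ref{reroot}), for each $M$ the set $\{x:N\mu_n(x)>M\}$ has $\mu_n$-measure
tending to one. It has at most $N/M$ elements, so we may let $M$ grow slowly.
Finally, the law of the walk until it leaves a ball depends only on the next
larger ball, and on $G$ the first excursion is almost surely finite. Hence $R_n$
is tight. \Cox

\section{Nonamenable graphs}

The idea is to impose a field $h>0$ and lower it. If $G_n$ were recurrent, the
effect of the field would pass continuously through intermediate values, and
Lemma~\ref{liouville} leaves no room for these.

Consider a unimodular transitive graph with $h>0$, and define
$$u=h\,\gh\one,\qquad u_r=h\,(g_{B(o,r)}\one)(o),\qquad \Phi(h)=\E\sqrt{u(o)} .$$

\begin{lem}\label{field}
The function $u$ is positive and finite, and $Hu=h$. Moreover
$\psi^r(o)\to u(o)$ in $L^1$, and for $r\geq1$,
\begin{equation}\label{rate}
0\leq\E(u(o)-u_r)\leq\frac{\E W_o}{hr} .
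\end{equation}
The function $\Phi$ is continuous on $(0,\infty)$, and $\Phi(h)$ tends to
$\E\sqrt{\psi(o)}$ from above as $h\to0$. Here $\psi$ refers to the model with
$h=0$.
\end{lem}

\pf Since $u_r\leq\psi^r(o)$ and $u_r\uparrow u(o)$, we have
$\E(u(o)\,|\,W)\leq1$. So $u$ is finite, and $Hu=h$. Put
$$D_r=\psi^r(o)-u_r=\big(g_{B(o,r)}\eta_{B(o,r)}\big)(o).$$
By the first inequality in (\ref{diverge}) and mass transport,
$$\sum_r\E D_r\leq\E\sum_x\gh(o,x)W_x=h^{-1}\,\E\,W_ou(o)\leq h^{-1}\,\E W_o .$$
The numbers $\E D_r=1-\E u_r$ are nonincreasing, so $\E D_r\leq\E W_o/(hr)$. This
gives $\E u(o)=1$, the bound (\ref{rate}), and the convergence in $L^1$.

For fixed $r$, both $\E\sqrt{u_r}$ and $\E\sqrt{\psi^r(o)}$ are continuous in
$h\geq0$, because the laws are weakly continuous and the square roots are
bounded in $L^2$. By (\ref{rate}), $\Phi$ is a locally uniform limit of
continuous functions on $(0,\infty)$. The martingale property gives
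$\Phi(h)\leq\E\sqrt{\psi^r(o)}$. Letting $h\to0$ and then $r\to\infty$ shows that
$\limsup_{h\to0}\Phi(h)\leq\E\sqrt{\psi(o)}$. The inequality
$\Phi(h)\geq\E\sqrt{\psi(o)}$ follows from Proposition~\ref{known}$(iv)$. \Cox

\noindent{\bf Proof of Theorem \ref{nonam}:} The limit $G$ is again transitive
and unimodular. Its return probabilities are limits of those of $G_n$, so it is
$\rho$-nonamenable. On each of these graphs $\P(\psi>0)$ is $0$ or $1$, by
Lemma~\ref{cheeger}$(ii)$ applied to the indicator of $\{\psi>0\}$.

Suppose that the walk on $G$ with parameter $a$ is transient, and put
$$2\tau=\E\sqrt{\psi(o)}>0 .$$
Suppose also, passing to a subsequence, that the walk on $G_n$ with parameter
$a_n$ is recurrent for every $n$. Let $\Phi_n$ be the function $\Phi$ for
$(G_n,a_n)$. For fixed $h>0$, local convergence and (\ref{rate}) show that
$\Phi_n(h)$ converges to the corresponding quantity for $(G,a)$, which is at
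least $2\tau$. On the other hand $\Phi_n(0+)=0$. By continuity there are
$h_n\to0$ such that, for all large $n$,
\begin{equation}\label{half}
\Phi_n(h_n)=\tau .
\end{equation}

Consider $u$ on $G_n$ with field $h_n$, and let $m_n$ be a median of $\ln u(o)$.
By (\ref{harnack}) and Lemma~\ref{cheeger}$(ii)$, $\E|\ln u(o)-m_n|$ is bounded.
Since $\E u(o)=1$, the $m_n$ are bounded above. By (\ref{half}) and the
Cauchy--Schwarz inequality, $\P(\sqrt{u(o)}\geq\tau/2)\geq\tau^2/4$, so the $m_n$
are also bounded below. Thus $\ln u(o)$ is tight.

Along a subsequence, $(G_n,o,W,\beta,u)$ converges to a unimodular limit
$(G,o,W,\beta,u)$. In the limit $(W,\beta)$ has the law with parameter $a$ and no
field, $u>0$, and $Hu=0$. By Lemma~\ref{liouville}$(i)$, $u=c\psi$ for a random
$c>0$. Apply Lemma~\ref{cheeger}$(ii)$ on $G_n$ to $u/(u+\psi^r)$, and let
$n\to\infty$ and then $r\to\infty$, as in Step 2 above. This shows that $c$ is
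deterministic.

By Lemma~\ref{field}, the variables $u(o)$ on $G_n$ satisfy (\ref{sym}). Their
reciprocals are tight, so they are uniformly integrable. Hence the limit has
mean one, and $c=1$. But then (\ref{half}) gives $\E\sqrt{\psi(o)}=\tau$, contrary
to the definition of $\tau$. This proves the first assertion.

For $(i)$, take $G_n=G$: the set of parameters for which the walk is transient
is open. For $(ii)$, take $a_n=a>a_c(G)$. For $(iii)$, note that $G_n$ has degree
$d$ for large $n$. If $(d-1)I(a)<1$, then Lemma~\ref{saw} gives
$$\E\sqrt{\psi^r(o)}\leq\sum_{m>r}d(d-1)^{m-1}I(a)^m\to0 ,$$
so the walk is recurrent on $G_n$ and on $T_d$. If $(d-1)I(a)>1$, the walk on
$T_d$ is transient, and $(ii)$ applies. \Cox

\noindent{\bf Proof of Corollary \ref{rrg}:} Random $d$-regular graphs are
expanders with probability tending to one \cite{Bo}, and they converge locally
to $T_d$ in probability. So it suffices to treat deterministic $d$-regular
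expanders converging to $T_d$. By the last paragraph and
Theorem~\ref{nonam}$(i)$, the walk on $T_d$ is transient exactly when
$(d-1)I(a)>1$. Theorem~\ref{main} now gives the first two assertions.

If $(d-1)I(a)<1$, let $v=g(z,\cdot)/g(z,z)$, and apply Lemma~\ref{saw} with $U$
the complement of $z$. Summing over the starting point of the path,
$$\E\sum_x\sqrt{v(x)}\leq1+\sum_{m\geq1}d(d-1)^{m-1}I(a)^m<\infty .$$
Since $1/\mu_n(z)=\sum_xv(x)\leq\big(\sum_x\sqrt{v(x)}\big)^2$, the last assertion
follows. \Cox

\noindent Keywords: reinforced random walk, vertex-reinforced jump process, RWRE,
critical point, expander, random regular graph, nonamenable graph, local weak
limit

\noindent Subject classification: Primary: 60K37. Secondary: 60K35, 05C48, 82B44.

\renewcommand{\baselinestretch}{1.0}\normalsize
\end{document}
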